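\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{observation}[lemma]{Observation}
\newenvironment{proof}{\par\smallskip\noindent{\bf Proof:}\ }{\hfill\rule{.5em}{.5em}\par\smallskip}

\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceiling}[1]{\lceil #1\rceil}
\newcommand{\key}{\textnormal{key}}
\newcommand{\load}{\textnormal{load}}
\newcommand{\MSB}{\textnormal{msb}}
\newcommand{\FIND}{\textnormal{find}}
\newcommand{\NARROW}{\textnormal{narrow}}
\newcommand{\ABOVE}{\textnormal{above}}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Planar Point Location\\ with Optimal Query Time on the Word RAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to maintain a set $S$ of $n$ non-crossing line segments with
$\ell$-bit integer coordinates, on a word RAM with word length $w\geq\ell$,
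under the following operations:
\begin{itemize}
\item insert$(e)$ adds the segment $e$ to $S$.
\item delete$(e)$ removes the segment $e$ from $S$.
\item above$(q)$ returns the first segment hit by a ray going up from the point $q$.
\end{itemize}
A query takes $O(\log n/\log\log n)$ worst-case time, and an update takes
$O(\ell\log^7 n)$ expected amortized time. This is the standard form of dynamic
planar point location, for which the best query time known with polylogarithmic
updates was $O(\log n)$. Sublogarithmic bounds were known for static sets
[Chan and P\v{a}tra\c{s}cu, FOCS'06] and for horizontal segments. When the word
length and the update time are polylogarithmic, our query time is optimal by a
lower bound of Alstrup, Husfeldt, and Rauhe [FOCS'98].

For $w=\Theta(\log n)$ we get faster updates and a tight trade-off. For every
update time $t_u$ between $\log^{2+\eps}n$ and $n$, the optimal query time is
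$\Theta(\log n/\log t_u)$.

One of our subroutines is the dynamic fusion node of P\v{a}tra\c{s}cu and Thorup
[FOCS'14], which searches integers by matching with don't cares. A point among
slanted segments has no integer key to match. We match the two segments that
currently enclose the point or, for short coordinates, the few leading digits
of a key that a nearby segment lets us predict.
\end{abstract}

\section{Introduction}
We study a dynamic set $S$ of $n$ line segments in the plane. The segments are
{\em non-crossing}, meaning that their relative interiors are disjoint, but
they may have any slopes. The operations are:
\begin{itemize}
\item insert$(e)$ adds a segment $e$ that crosses no segment of $S$.
\item delete$(e)$ removes the segment $e$ from $S$.
\item above$(q)$ returns the first segment of $S$, if any, hit by a vertical
ray going up from the point $q$.
\end{itemize}
If $S$ is the edge set of a connected subdivision, then the edge above $q$
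identifies the face containing $q$, so this is the problem of dynamic planar
point location.

We work on the word RAM with $w$-bit words and the usual instructions,
including multiplication and division. All coordinates are $\ell$-bit integers
with $\ell\leq w$. Our main result is a data structure with
\[
\textnormal{query time }O(\log n/\log\log n),\qquad
\textnormal{update time }O(\ell\log^7 n),\qquad
\textnormal{space }O(n\ell\log^3 n).
\]
Queries are always answered correctly, and their time bound is worst-case and
independent of $\ell$ and $w$. The update time is amortized and expected, for
any update sequence chosen independently of our random bits.

The query time is the best possible when $w$ and the update time are
polylogarithmic in $n$. This follows from the cell-probe lower bound of
Alstrup, Husfeldt, and Rauhe \cite{AHR98} for marked ancestors, which shows
that update time $t_u$ forces query time $\Omega(\log n/\log(t_uw\log n))$.

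In the common case $w=\Theta(\log n)$, we meet this lower bound for almost the
whole range of update times. For any constant $\eps>0$ and any $t_u$ with
$\log^{2+\eps}n\leq t_u\leq n$, a second and much simpler data structure has
expected amortized update time $O(t_u)$, space $O(nt_u)$, and worst-case query
time
\[O(\log n/\log t_u).\]
In particular, updates in $O(\log^{2+\eps}n)$ time suffice for queries in
$O(\log n/\log\log n)$ time.

Previous work on general segments stopped at logarithmic query time. A segment
tree answers queries in $O(\log^2 n)$ time, and Cheng and Janardan \cite{CJ92}
got this bound with linear space and logarithmic updates. Baumgarten, Jung, and
Mehlhorn \cite{BJM94} reduced the query time to $O(\log n\log\log n)$. Arge,
Brodal, and Georgiadis \cite{ABG06} obtained $O(\log n)$ with linear space and
polylogarithmic updates, and Chan and Nekrich \cite{CN15} brought the update
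time down to $O(\log^{1+\eps}n)$. Finally, Nekrich \cite{Nek21} achieved
$O(\log n)$ for both queries and updates in linear space. This query time is
optimal for algorithms that only compare the query point with lines.

On the word RAM one can hope for more. Chan and P\v{a}tra\c{s}cu \cite{CP09}
solved the {\em static\/} problem with query time $O(\log n/\log\log n)$. The
same query time is known for dynamic sets of {\em horizontal\/} segments, see
Chan and Tsakalidis \cite{CT18} and the references there, and Demaine and
P\v{a}tra\c{s}cu \cite{DP07} obtained it for dynamic convex hull queries. For
dynamic sets of general segments, it has to our knowledge been open whether any
$o(\log n)$ query time is possible with polylogarithmic updates, even for
$w=\Theta(\log n)$.

What we settle is the query time. Our update time and space are larger than
those of Nekrich \cite{Nek21}, and we do not claim that they are optimal. Also,
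our update time is polylogarithmic in $n$ only if $\ell$ is.

\paragraph{Contents and techniques}
The dynamic fusion node of P\v{a}tra\c{s}cu and Thorup \cite{PT14} first makes
a match in which many bits are don't cares, and then repairs the outcome by an
exact comparison with the matched key. We use the node for rank and select in
small sets, and our searches among segments resemble its scheme.
Section \ref{sec:prelim} recalls the fusion node and the segment tree, and
explains where the earlier methods lose a factor $\log\log n$. In Section
\ref{sec:node}, we use that the two segments enclosing the query point have
integer keys in every list further down the tree, even though they are not
stored there. Matching these keys lets us enter each list in constant time,
without fractional cascading. Section \ref{sec:weights} is the technical core.
It maintains weights that make the costs of the searches in successive lists
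telescope. Section \ref{sec:tree} combines these parts into the main result,
and Section \ref{sec:lower} derives the matching lower bound from \cite{AHR98}.
Section \ref{sec:short} gives the trade-off for short coordinates. There we
match the query point itself, with don't cares for the digits we do not yet
know.

\section{Notation and earlier techniques}\label{sec:prelim}
We write $\lg$ for $\log_2$. Arithmetic on integers and fractions of $O(w)$ bits
takes constant time, and so does finding the index $\MSB(y)$ of the most
significant set bit of an integer $y$ \cite{FW93}. There are at most
$2^{4\ell}$ possible segments, so $\log n=O(\ell)$. All our tables use dynamic
perfect hashing \cite{DKM94}, which gives linear space, look-ups in constant
worst-case time, and updates in constant expected amortized time.

\paragraph{Coordinates}
We view a segment $e$ as a linear function with height $e(x)$ at $x$.
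Degeneracies are resolved by moving the query point $q=(q_x,q_y)$
infinitesimally to the right, so vertical segments are never hit and can be
ignored. A move of $2^{-2\ell}$ has the same effect, since slopes are smaller
than $2^\ell$ in absolute value and a segment that passes over or under $q$
does so at distance more than $2^{-\ell}$. We therefore multiply all
$x$-coordinates by $2^{3\ell+2}$ and then add $2^{\ell+2}$ to $q_x$.

From now on, coordinates are integers in $[0,2^b)$ with $b=4\ell+2$, and $q_x$
is at distance at least $2^{\ell+2}$ from the $x$-coordinate of every endpoint.
At an integer $x$, heights are fractions with denominators less than $2^b$, so
distinct heights differ by more than $2^{-2b}$. We say that $e$ is {\em
above\/} $q$ if $e(q_x)\geq q_y$, and {\em below\/} $q$ otherwise. The
horizontal lines at heights $-1$ and $2^b$ serve as {\em sentinels}.

\paragraph{Parameters}
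We divide time into phases. A phase starts by inserting the current segments
into an empty structure, and it ends when the number of further updates reaches
half the number of these segments. Within a phase we can thus treat $n$ as a
fixed number, larger than a suitable constant, that bounds the number of
endpoints inserted. Let $d$ be the power of two with
$\sqrt{\lg n}\leq d<2\sqrt{\lg n}$, and let $H$ be the least integer with
$d^H>n$. Then
\[H=\Theta(\log n/\log\log n),\qquad d=O(H),\qquad d^2=O(\ell).\]

\paragraph{Dynamic fusion nodes}
P\v{a}tra\c{s}cu and Thorup \cite{PT14} maintain a set of $w^{O(1)}$ integers
of $w$ bits in linear space, with insert, delete, rank, and select in constant
time. Here the rank of any integer $y$ is the number of stored keys smaller
than $y$, and select returns the stored key of a given rank. A stored key is
represented by the bits at which it branches in the trie, its other bits being
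don't cares. The query matches exactly one key, and the first bit where the two
really differ determines a second match that yields the rank. By simulating
longer words, we may use keys of $O(w)$ bits.

We also need the parallel comparison of Fredman and Willard \cite{FW93}. If a
non-decreasing sequence of integers is packed in equally long fields, with one
spare bit per field and $O(w)$ bits in total, then we can count in constant
time how many of them are smaller than a given integer.

\paragraph{Segment tree}
We use a segment tree of degree at most $2d$. Each node has a {\em slab}, which
is an open vertical strip. The root has height $H$ and slab $-2<x<2^b$, and all
leaves have height $0$. The slab of a node is divided among its children by
vertical lines through endpoints. These lines are kept in a fusion node, so we
find the child whose slab contains $q$ in constant time. We require that a node
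of height $j$ has fewer than $d^j$ endpoints in its slab. Endpoints are counted
with multiplicity, including those deleted during the phase.

A segment {\em spans\/} a node $u$ if it goes all the way across the slab of
$u$. The segments spanning $u$ have a well-defined vertical order. The list
$L(u)$ holds, in this order, the two sentinels and the segments of $S$ that span
$u$ but not its parent. Such a segment has an endpoint in the slab of the
parent, so each segment is in at most $4d$ lists of each height. No segment of
$S$ spans the root, and the slab of a leaf contains no endpoints. Hence each
segment of $S$ meeting the vertical line through $q$ is in exactly one list on
the path from the root to the leaf containing $q$.

A {\em list update\/} inserts or deletes one segment in one list.
\begin{lemma}\label{lem:shape}
The tree can be maintained with $O(d^2H^2)$ list updates and $O(dH^2)$ node
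creations per update to $S$, both amortized. Nodes are created and destroyed
only in subtrees whose lists contain nothing but sentinels.
\end{lemma}
\begin{proof}
We use partial rebuilding. To build the tree below a node $v$ of height
$j\geq1$, we cut its slab through every $\ceiling{d^{j-1}/2}$th endpoint in the
order by $x$, and recurse. This gives at most $2d$ children, each with fewer
than $d^{j-1}/2$ endpoints.

Before inserting a segment in its lists, we register its two endpoints, one at
a time. If some node gets too many endpoints, let $v$ be the parent of the
highest such node, and let $j$ be the height of $v$. We empty all lists
strictly below $v$, build the tree below $v$ anew, and fill the new lists. This
involves fewer than $d^j$ segments, hence $O(d^{j+1}H)$ list updates, and it
creates $O(d^jH)$ nodes. We charge the work to the more than $d^{j-1}/2$
endpoints that the overfull child has received since it was created. An
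endpoint is charged at most once for each height.
\end{proof}

\paragraph{Corridors and gaps}
A {\em corridor\/} at a node $u$ is a pair $C=(s,t)$ of segments or sentinels
spanning $u$, with $s$ lower than $t$. They need not belong to $L(u)$, and $C$
is also a corridor at every descendant of $u$. A segment spanning $u$ is {\em
inside\/} $C$ if it is strictly between $s$ and $t$ in the slab of $u$. A point
$q$ of the slab is {\em in\/} $C$ if $s$ is below $q$ and $t$ is above $q$. For
the query point $q$, we write $|C|=t(q_x)-s(q_x)$.

A {\em gap\/} of $u$ is a corridor formed by two consecutive elements of
$L(u)$. A gap is {\em inside\/} $C$ if both of its segments are. Note that a
gap bounded by a sentinel is not inside any corridor.

\paragraph{Why a higher degree is not enough}
A query meets only $H+1$ lists, but there are two obstacles to handling them in
$O(H)$ time. First, dynamic fractional cascading \cite{MN90} spends
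$O(\log\log n)$ time in moving from one list to the next, which cancels the
gain from the degree. Munro and Nekrich \cite{MN19} use weighted searches with
telescoping costs, in the spirit of Preparata's trapezoid method \cite{Pre81},
but their dynamic external-memory structure also loses doubly logarithmic
factors. Second, we do not know how to locate a point among $d$ slanted
segments in constant time. The step of Chan and P\v{a}tra\c{s}cu \cite{CP09}
may have to be repeated, and each repetition is paid for by a large shrinking
of the region around $q$. This requires nested regions, and the gaps containing
$q$ in successive lists are not nested.

We deal with both obstacles by carrying a single corridor down the tree, formed
by the two closest segments seen so far.

\section{Fusion nodes for segments}\label{sec:node}
In this section we fix a node $u$ and show how to restrict a set of segments to
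a corridor that the set knows nothing about.
\begin{lemma}\label{lem:node}
We can maintain a set $P$ of segments spanning $u$, using $O(\ell)$ words per
segment and $O(\ell d)$ expected amortized time per update, and support the
following operations for any corridor $C=(s,t)$ at $u$.
\begin{itemize}
\item $\FIND(P,C)$ returns a segment of $P$ inside $C$, if there is one, in
constant time.
\item $\NARROW(P,C,q)$ assumes that $q$ is in $C$ and that at most $2d$
segments of $P$ are inside $C$. It returns the corridor $C'$ formed by the
nearest segments of $P\cup\{s,t\}$ below and above $q$. The time is
$O\left(1+\frac dw\lg\frac{|C|}{|C'|}\right)$.
\end{itemize}
\end{lemma}
The rest of the section proves the lemma. Let the slab of $u$ be $x_0<x<x_1$.
Both ends are even, so the midpoint is an integer. For any segment $e$
spanning $u$, we define
\[\key(e)=\left\lfloor 2^{2b}\left(e\left(\tfrac{x_0+x_1}2\right)+1\right)\right\rfloor.\]
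Keys have $O(\ell)$ bits, are computed in constant time, and increase strictly
with the vertical order. In particular $s$ and $t$ have keys. For use in
updates, we keep $P$ in a balanced search tree and a sorted linked list.

\subsection{Matching a corridor with don't cares}
A {\em pattern\/} is a string of the same length as a key, consisting of some
bits followed by zero or more don't cares. For each pattern that matches a key
from $P$, a table holds the lowest and the highest matching segment. An update
affects $O(\ell)$ patterns. We treat them in order of increasing number of
don't cares, so that each entry follows from the two entries in which its first
don't care is replaced by a bit.

We implement $\FIND$ by a known method for one-dimensional range queries
\cite{MNSW98,ABR01}. We want a key in $[y_0,y_1]$, where $y_0=\key(s)+1$ and
$y_1=\key(t)-1$. If $y_0>y_1$ there is none, and if $y_0=y_1$ one look-up
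suffices. Otherwise let $j=\MSB(y_0\oplus y_1)$, and let $\pi_0$ and $\pi_1$ be
$y_0$ and $y_1$ with their last $j$ bits turned into don't cares. Every integer
in $[y_0,y_1]$ matches $\pi_0$ or $\pi_1$. All integers matching $\pi_0$ are
smaller than $y_1$, and all those matching $\pi_1$ are larger than $y_0$. So if
$[y_0,y_1]$ contains a key, then it contains the highest match of $\pi_0$ or the
lowest match of $\pi_1$, and we test both.

\subsection{From one match to all matches}
The match is an arbitrary segment $e$ inside $C$. To get the others, each
$e\in P$ has a dynamic fusion node with the keys of $e$ and of the up to $2d$
nearest segments of $P$ on either side. An update to $P$ translates into $O(d)$
updates to these nodes, each taking constant time.

The operation $\NARROW$ starts by calling $\FIND$, and returns $C$ if nothing
is found. Otherwise, the fusion node of the match contains all segments of $P$
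inside $C$, and the ranks of $\key(s)+1$ and $\key(t)$ in it tell us which they
are. Call them $e_0,\ldots,e_m$ from the bottom up, where $m<2d$. We can access
any $e_i$ in constant time, by a select followed by a look-up in the table. If
$e_0$ is above $q$ we return $(s,e_0)$, and if $e_m$ is below $q$ we return
$(e_m,t)$. It remains to handle the case where $q$ is in $(e_0,e_m)$.

\subsection{Locating the point}
We now use a variant of the step of Chan and P\v{a}tra\c{s}cu \cite{CP09},
measuring progress on the vertical line through $q$. Define
\[\alpha_i=\frac{e_i(x_0)-e_0(x_0)}{e_m(x_0)-e_0(x_0)},\qquad
\beta_i=\frac{e_i(x_1)-e_0(x_1)}{e_m(x_1)-e_0(x_1)},\]
where $0/0=0$. Both sequences are non-decreasing in $[0,1]$. Let
$p=\ceiling{w/d}+4$ and $M=2^p$. The {\em sketch\/} of $e_0,\ldots,e_m$ consists
of the vectors $(\floor{M\alpha_i})_i$ and $(\floor{M\beta_i})_i$, packed in
fields of $2p+3$ bits. It has $O(w)$ bits. We store a sketch for every run of
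between $2$ and $2d$ consecutive segments of $P$, in an array at the lowest
segment of the run. An update makes us recompute $O(d^2)$ sketches, in $O(d^3)$
time.

Let $Z=e_m(q_x)-e_0(q_x)>0$. In constant time we compute
\[z=\frac{q_y-e_0(q_x)}Z,\qquad
\lambda=\frac{q_x-x_0}{x_1-x_0}\cdot\frac{e_m(x_1)-e_0(x_1)}Z.\]
Both numbers are in $[0,1]$. By linearity, the relative height
$z_i=(e_i(q_x)-e_0(q_x))/Z$ of $e_i$ equals $(1-\lambda)\alpha_i+\lambda\beta_i$,
and $e_i$ is above $q$ if and only if $z_i\geq z$. Two multiplications and an
addition give us the packed vector of the numbers
\[c_i=(M-\floor{M\lambda})\floor{M\alpha_i}+\floor{M\lambda}\floor{M\beta_i}\leq M^2,\]
which are non-decreasing in $i$. The rounding of $M\alpha_i$ and $M\beta_i$
changes $c_i$ by at most $M$ in total, and so does the rounding of $M\lambda$.
Hence
\[|c_i-M^2z_i|\leq 2M.\]
Put $c=\floor{M^2z}$. If $c_i<c-3M$ then $e_i$ is below $q$, and if $c_i>c+3M$
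then $e_i$ is above $q$. The remaining indices form an interval, which we find
with two parallel comparisons. If it is empty, we are done. Otherwise, let it
be $[i,j]$, and compare $q$ exactly with $e_i$ and $e_j$. Unless $q$ is in
$(e_i,e_j)$, we again know the side of every segment and are done. If $q$ is in
$(e_i,e_j)$, we repeat the step with the sketch of $e_i,\ldots,e_j$. In that
case
\[z_j-z_i\leq 10/M\leq 2^{-w/d}.\]
Each repetition thus shrinks the corridor around $q$ by a factor of at least
$2^{w/d}$. All these corridors are contained in $C$ and contain $C'$, which
gives the time bound for $\NARROW$.

An update takes $O(\log n+\ell+d^3)=O(\ell d)$ time, and a segment uses
$O(\ell+d)=O(\ell)$ words. This proves Lemma \ref{lem:node}.

\section{Dynamic weights}\label{sec:weights}
A list may have many segments inside the corridor, and then we need several
calls to $\NARROW$ on finer and finer samples of the list. To bound the total
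number of calls, we want to reach a gap early if much remains to be searched
inside it. We therefore give each gap $\gamma$ a positive integer weight
$\omega(\gamma)$. For a corridor $C$ at $u$, let $W_u(C)$ be the total weight
of the gaps of $u$ inside $C$. We want every gap $\gamma$ of every node $v$ to
satisfy
\begin{equation}\label{eq:lower}
\omega(\gamma)\geq 1+\sum_{u\textnormal{ proper descendant of }v}W_u(\gamma).
\end{equation}
We cannot afford equality, for a new long segment may divide the lists of a
polynomial number of descendants. However, only the logarithm of the total
weight will matter, so there is room for large overestimates.
\begin{lemma}\label{lem:weights}
We can maintain weights such that, after each list update, (\ref{eq:lower})
holds and the total weight of all gaps is at most $d^{8H}$. Per list update,
the amortized number of gaps that are created or change weight is $O(H\log n)$,
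and the expected amortized time is $O(H^2\log^2n)$.
\end{lemma}
We prove the lemma in Sections \ref{sec:over} and \ref{sec:wupdate}.

\subsection{Overestimating by blocks}\label{sec:over}
As in a skip list \cite{Pug90}, a segment entering a list gets an independent
random {\em level\/} in $\{0,\ldots,H\}$. The level is at least $h$ with
probability $(2d)^{-h}$. Sentinels have level $H$. For $h\geq1$, an {\em
$h$-block\/} of $v$ is a corridor $B$ formed by two elements that are
consecutive among those of level at least $h$ in $L(v)$. Its load is
\[\load(B)=\sum_{u\textnormal{ descendant of $v$ at distance }h}W_u(B).\]
We will know all loads exactly. For each $h$, a gap $\gamma$ of $v$ is part of
exactly one $h$-block $B_h(\gamma)$ of $v$. We define
\[F(\gamma)=1+\sum_{h=1}^H\load(B_h(\gamma)).\]
Whatever is inside $\gamma$ is inside $B_h(\gamma)$, so $F(\gamma)$ is at least
the right hand side of (\ref{eq:lower}).

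To {\em refresh\/} $\gamma$ is to set $\omega(\gamma)=F(\gamma)$. Keeping all
gaps refreshed would be too slow. One changed load would change all weights in
a block, these could change loads in many blocks higher up, and so on. Besides
(\ref{eq:lower}), we only maintain
\begin{gather}
\omega(\gamma)\leq 2F(\gamma)\quad\textnormal{for every gap $\gamma$,}\label{eq:upper}\\
\textnormal{every $h$-block consists of at most $d^{5h}$ gaps.}\label{eq:block}
\end{gather}
\begin{observation}\label{obs:total}
If (\ref{eq:upper}) and (\ref{eq:block}) hold, the total weight is at most $d^{8H}$.
\end{observation}
\begin{proof}
There are at most $n+1$ nodes of each height, so the nodes of height $j$ have
at most $G=6dn$ gaps together. Let $T_j$ be the total weight of these gaps. A
gap at height $j-h$ is inside at most one $h$-block of its ancestor at height
$j$, and that block contributes to $F(\gamma)$ for at most $d^{5h}$ gaps
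$\gamma$. Thus
\[T_j\leq 2G+2\sum_{h=1}^jd^{5h}T_{j-h}.\]
By induction $T_j\leq4Gd^{6j}$, for the right hand side is then at most
$2G+8Gd^{6j}/(d-1)$, and $d\geq5$. Summing over $j$ gives at most $8Gd^{6H}$,
and $8G\leq n^2\leq d^{2H}$.
\end{proof}

A violation of (\ref{eq:block}) requires $d^{5h}$ consecutive segments of level
less than $h$. For a given time, list, position, and $h$, this has probability
\[(1-(2d)^{-h})^{d^{5h}}\leq \exp(-d^3)\leq\exp(-\lg^{3/2}n).\]
The tree and its lists do not depend on the random bits, and a phase offers
only $n^{O(1)}$ such choices. So (\ref{eq:block}) holds throughout the phase
with probability at least $1/2$. We check the affected blocks whenever a list
changes. If one is too large, we discard everything and replay the phase with
new random bits. This at most doubles the expected time, so from now on we
assume (\ref{eq:block}).

\subsection{Updating a list}\label{sec:wupdate}
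The gaps of each node are kept in a balanced search tree. With standard
augmentations it supports, in $O(\log n)$ time, counting the gaps or summing
$\omega$ over an interval, adding a number to $F$ over an interval, and finding
a gap maximizing $\omega-2F$. For each $h$, we also keep the $h$-blocks and
their loads in a search tree.

When a gap changes weight or disappears, at most one load changes at each
ancestor. We find the block by a binary search, and adjust its load and the
values $F$ of its gaps. This takes $O(H\log n)$ time in total, and we do it
immediately, so loads and values $F$ are always current.

A list update at $u$ replaces one gap by two, or two gaps by one. We proceed
as follows.
\begin{enumerate}
\item Remove the old gaps and add the new ones, for now with weight $0$. For
each $h\geq1$ up to the level of the updated segment, an $h$-block is split or
two are joined. Compute the loads of the resulting blocks from scratch, and
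bring $F$ up to date.
\item For each new gap $\gamma$ in turn, refresh $\gamma$. Then visit the proper
ancestors of $u$ from the bottom up, and at each of them refresh the gap that
has $\gamma$ inside it, if there is one.
\item As long as some gap violates (\ref{eq:upper}), refresh it.
\end{enumerate}

\paragraph{Correctness}
Step 1 does not increase the right hand side of (\ref{eq:lower}) for any old
gap, so afterwards only the new gaps violate (\ref{eq:lower}). A refresh of a
gap $\gamma'$ establishes (\ref{eq:lower}) for $\gamma'$. It can destroy
(\ref{eq:lower}) only for a gap $\gamma''$ at a proper ancestor that has
$\gamma'$ inside it. In Step 2, either $\gamma'=\gamma$ or $\gamma$ is inside
$\gamma'$. In both cases $\gamma$ is inside $\gamma''$, so $\gamma''$ is
refreshed later on the same way up. This is the reason that increases do not
spread: they stay within one chain of nested gaps. After Step 2,
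(\ref{eq:lower}) therefore holds everywhere. A refresh in Step 3 lowers a
weight, so it preserves (\ref{eq:lower}), and when Step 3 ends we also have
(\ref{eq:upper}).

A node created in Lemma \ref{lem:shape} has a single gap, to which we give
weight $1$. The gaps of created and destroyed nodes are bounded by sentinels
and contribute to no $W_u(C)$. Changes to the shape of the tree thus preserve
all our conditions.

\paragraph{Time}
We use the potential $\sum_\gamma\lg\omega(\gamma)\geq0$, summing over gaps of
positive weight. Step 1 does not raise it. Before Step 2, the total weight $T$
is $n^{O(1)}$ by Observation \ref{obs:total}. We always have
$F(\gamma)\leq T+1$, so a refresh at most doubles $T+1$. Step 2 makes at most
$2H+2$ refreshes. Hence all weights remain $n^{O(1)}$, and the potential grows
by $O(H\log n)$. Each refresh in Step 3 more than halves a weight and lowers
the potential by at least $1$. The amortized number of refreshes is therefore
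$O(H\log n)$.

Violations of (\ref{eq:upper}) can only arise at $u$ and its ancestors, so a
refresh, including the search for the gap, takes $O(H\log n)$ time. In Step 1,
the load of an $h$-block is computed by an interval sum at each of at most
$(2d)^h$ descendants. This takes $O((2d)^h\log n)$ time and is needed with
probability $(2d)^{-h}$, for deletions as well as insertions. The expected time
for Step 1 is thus $O(H\log n)$. This proves Lemma \ref{lem:weights}.

\subsection{Pivots}\label{sec:pivots}
Queries will see the weights only through samples of the lists. For each node
$u$ and each $k=0,\ldots,8H$, we maintain a set $P_k(u)\subseteq L(u)$ of {\em
pivots}, including the sentinels. The gaps between two consecutive pivots form
a {\em chunk}. We require:
\begin{itemize}
\item[(a)] A chunk with more than one gap has weight at most $d^k$.
\item[(b)] Two neighboring chunks have combined weight greater than $d^k$.
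\end{itemize}
Since weights are positive integers, (a) implies $P_0(u)=L(u)$.
\begin{observation}\label{obs:few}
If $W_u(C)\leq d^{k+1}$, then at most $2d$ segments of $P_k(u)$ are inside $C$.
\end{observation}
\begin{proof}
With $2d+1$ pivots inside $C$, we would have $d$ disjoint pairs of neighboring
chunks whose gaps are all inside $C$. By (b) they would weigh more than $d^{k+1}$.
\end{proof}

We repair each $P_k(u)$ when a list update is finished. A deleted segment
ceases to be a pivot, and both segments of each new or reweighted gap become
pivots. Every chunk is now a single gap or an unchanged part of an old chunk,
so (a) holds. Each new or reweighted gap has created $O(1)$ chunks, and (b) can
only fail at the pivots bounding these. We examine those pivots one by one,
dropping a pivot if its two current chunks have combined weight at most $d^k$.
This preserves (a), and as it only makes chunks heavier, it causes no new
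violation of (b).

For each $k$, a new or reweighted gap thus costs $O(1)$ interval sums and
$O(1)$ updates to $P_k(u)$.

\section{Point location with query time $O(\log n/\log\log n)$}\label{sec:tree}
Our data structure is the segment tree with the weights and pivots from Section
\ref{sec:weights}, where each set $P_k(u)$ is represented as in Lemma
\ref{lem:node}. A query moves down the tree with a corridor $C$ and a scale
$k$. The scale is not reset when we move to a child.

\paragraph{$\ABOVE(q)$}
\begin{itemize}
\item Let $C$ be the pair of sentinels, and let $k=8H$.
\item For each node $u$ whose slab contains $q$, from the root down, repeat the
following as long as $\FIND(P_0(u),C)$ finds a segment:
\begin{itemize}
\item $C=\NARROW(P_k(u),C,q)$.
\item If $\FIND(P_0(u),C)$ still finds a segment, set $k=k-1$.
\end{itemize}
\item Return the upper segment of $C$, or ``none'' if it is the sentinel.
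\end{itemize}
By Observation \ref{obs:few}, the next lemma shows that all calls to $\NARROW$
are legal.
\begin{lemma}\label{lem:query}
At each call to $\NARROW$, we have $k\geq0$ and $W_u(C)\leq d^{k+1}$.
\end{lemma}
\begin{proof}
We prove along the way that when we arrive at a node $u$,
\begin{equation}\label{eq:entry}
W_{u'}(C)\leq d^{k+1}\quad\textnormal{for $u'=u$ and all descendants $u'$ of $u$.}
\end{equation}
At the root, this follows from Lemma \ref{lem:weights}. Assume it for $u$. It
covers the first call at $u$.

After a call with scale $k$, no segment of $P_k(u)$ is inside $C$, so in the
slab of $u$, the corridor $C$ is contained in a single chunk. Suppose that we
go on to decrease $k$. Then a segment of $L(u)$ is inside $C$, so the chunk has
more than one gap. By (a), the chunk weighs at most $d^k$, and $k\geq1$. All
gaps of $u$ inside $C$ belong to the chunk, so $W_u(C)\leq d^k$. This is the
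claim for the next call, which has scale $k-1$.

Now consider the moment we leave $u$. If $k$ was not decreased at $u$, then
(\ref{eq:entry}) carries over to the child because $C$ has only shrunk.
Otherwise, in terms of the current $k$, the last decrease showed that $C$ is
contained in a chunk of weight at most $d^{k+1}$. No segment of $L(u)$ is
inside $C$ any more, so $C$ is contained in one gap $\gamma$ of that chunk. For
every proper descendant $u'$ of $u$, we get from (\ref{eq:lower}) that
$W_{u'}(C)\leq W_{u'}(\gamma)\leq\omega(\gamma)\leq d^{k+1}$.
\end{proof}

The point $q$ is in $C$ at all times, and when we leave a node, no segment of
its list is inside $C$. Every segment meeting the vertical line through $q$ is
in one of the visited lists, so the answer is correct.

Each call to $\NARROW$ is followed by a decrease of $k$ or by our leaving the
node, so there are at most $9H+1$ calls. Their corridors are nested, with $|C|$
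starting at $2^b+1$ and staying above $2^{-2b}$. By Lemma \ref{lem:node}, the
worst-case query time is
\[O\left(H+\frac dw\lg\frac{2^b+1}{2^{-2b}}\right)=O(H+d)=O(\log n/\log\log n).\]

\paragraph{Update time and space}
In the amortized sense, an update to $S$ causes $O(d^2H^2)$ list updates, and
each of these creates or reweights $O(H\log n)$ gaps. Each such gap causes
$O(H)$ updates to pivot sets, at an expected cost of $O(\ell d)$ each. This
dominates the other work, so the expected amortized update time is
\[O(\ell d^3H^4\log n)=O(\ell\log^7n).\]
The lists have total length $O(ndH)$, and a list element is in $O(H)$ pivot
sets. The space is thus $O(n\ell dH^2)=O(n\ell\log^3n)$ words. This completes
the proof of our main result.

\paragraph{Faces}
To name the faces of a connected subdivision, we use the standard reduction
(see, e.g., \cite{CJ92}) that keeps the boundary of each face in a search tree
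supporting split and concatenate. With B-trees of degree $\Theta(d)$, an edge
update costs $O(d\log n)$ extra time, and we get from an edge to the root that
names its face in $O(H)$ time.

\section{Lower bounds}\label{sec:lower}
In the marked ancestor problem, we have a fixed rooted tree with $n$ nodes. An
update marks or unmarks a node, and a query asks if a given leaf has a marked
ancestor. Alstrup, Husfeldt, and Rauhe \cite{AHR98} proved that in the
cell-probe model with $w$-bit cells, update time $t_u$ implies query time
\begin{equation}\label{eq:ahr}
\Omega\left(\frac{\log n}{\log(t_uw\log n)}\right).
\end{equation}
The bound allows amortization and Las Vegas randomization. They also noted that
it applies to ray shooting, and we recall the reduction.

Number the leaves from left to right, starting from $1$. A node at depth $h$
whose leaves are $i,\ldots,j$ is represented by the horizontal segment from
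$(2i-1,n-h)$ to $(2j+1,n-h)$, which is in $S$ exactly when the node is marked.
These segments do not cross, and their coordinates have $\lg n+O(1)$ bits. Leaf
$i$ has a marked ancestor if and only if there is a segment above $(2i,0)$.

If $w$ and $t_u$ are polylogarithmic, then (\ref{eq:ahr}) is
$\Omega(\log n/\log\log n)$, matching Section \ref{sec:tree}. If
$w=\Theta(\log n)$ and $t_u\geq\log n$, it is $\Omega(\log n/\log t_u)$, which
we match next for $t_u\geq\log^{2+\eps}n$.

\section{Optimal trade-off for short coordinates}\label{sec:short}
We now give a data structure that needs no weights. It reuses only the
conventions on coordinates and hashing from Section \ref{sec:prelim}.
\begin{lemma}\label{lem:short}
For any power of two $K$ with $16\leq K\leq2^\ell$, we can answer queries in
$O(\ell/\log K)$ worst-case time, with $O(K^4\ell^2)$ expected amortized update
time and $O(nK^4\ell^2)$ space.
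\end{lemma}
Suppose that $w=\Theta(\log n)$ and $\log^{2+\eps}n\leq t_u\leq n$. Choosing
$K^4=\Theta(t_u/\log^2n)$, we have $\log K=\Theta(\log t_u)$. The lemma then
gives update time $O(t_u)$ and query time $O(\log n/\log t_u)$, as claimed in
the introduction.

The idea of the proof is to give $q$ a key by sliding it to the left wall of a
slab, parallel to the best segment $t$ found so far. The other segments are not
quite parallel to $t$, so only the leading digits of this key are meaningful,
and we treat the rest as don't cares. The match either settles the list or
gives a segment much closer to $q$, from which we can predict more digits. For
this to work, segments that are close must be almost parallel.

\paragraph{Padded slabs}
We use a fixed tree of degree $K$. Its nodes of height $j$ are the intervals
$u=[a,a+K^j)$, where $a$ is a multiple of $K^j$. The root is the shortest such
interval containing $[0,2^b)$, so the height is $O(\ell/\log K)$. We pad $u$ to
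\[u^+=[a-K^{j+1},\;a+K^j+K^{j+1}],\]
and say that a segment {\em covers\/} $u$ if its $x$-range contains $u^+$. A
segment covering a node also covers its children. Now $L(u)$ denotes the
segments of $S$ that cover $u$ but not its parent. Thus each segment is cut
into pieces that shrink towards its endpoints, as in a Whitney decomposition.

If $e\in L(u)$, then the padded interval of the parent of $u$ contains the
$x$-coordinate of an endpoint of $e$. A point is in $O(K)$ padded intervals of
each height, so $e$ is in $O(K^2)$ lists of each height. No segment of $S$
covers the root. On the other hand, $q_x$ is at distance at least
$2^{\ell+2}\geq K+1$ from all endpoints, so a segment meeting the vertical line
through $q$ covers the leaf containing $q_x$. It is therefore in one of the
lists on the path to that leaf.
\begin{observation}\label{obs:parallel}
Let $q_x\in u=[a,a+K^j)$. Let $t$ and $e$ be segments of $S$ or sentinels that
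cover $u$, and let $D(x)=t(x)-e(x)$. Then $|D(a)-D(q_x)|\leq|D(q_x)|/K$.
\end{observation}
\begin{proof}
The linear function $D$ does not change sign within distance $K^{j+1}$ of
$q_x$, so its slope is at most $|D(q_x)|/K^{j+1}$ in absolute value. Moreover,
$|a-q_x|<K^j$.
\end{proof}

\paragraph{The table}
In $L(u)$, we use the height $e(a)$ at the left end of $u$ as the key of $e$. A
{\em precision\/} is a power $\sigma$ of $K$, possibly with a negative exponent,
between $2^{-b}/K^2$ and $2^b$. There are $O(\ell/\log K)$ precisions. A
multiple $g$ of $\sigma$ stands for a key whose digits below $\sigma$ are don't
cares. For the triple $(u,\sigma,g)$, a table holds
\begin{itemize}
\item the highest $e^-\in L(u)$ with $g-K^2\sigma\leq e^-(a)<g$, and
\item the lowest $e^+\in L(u)$ with $g\leq e^+(a)\leq g+K^2\sigma$.
\end{itemize}
The triple has $O(\ell)$ bits, and it is stored only if $e^-$ or $e^+$ exists.

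Each non-empty list is also kept in a balanced search tree, found by hashing.
Inserting or deleting $e$ in $L(u)$ affects at most $2K^2+1$ entries of each
precision. Each of them is corrected in constant expected amortized time, given
the two neighbors of $e$ in $L(u)$. Since $e$ is in $O(K^2\ell)$ lists, the
update time and space are as stated in Lemma \ref{lem:short}.

\paragraph{$\ABOVE(q)$}
We start with $t$ as the upper sentinel, and visit the nodes $u=[a,a+K^j)$
containing $q_x$ from the root down. The segment $t$ is always above $q$ and
covers the current node. At $u$ we do as follows.
\begin{itemize}
\item Let $\delta=t(q_x)-q_y$. If $\delta=0$, return $t$. Otherwise
$2^{-b}\leq\delta\leq2^b$.
\item Let $y=t(a)-\delta$ be the predicted key of $q$. Let $\sigma$ be the
precision with $\delta/K^2<\sigma\leq\delta/K$, and let $g$ be the least
multiple of $\sigma$ with $g\geq y+\delta/K$.
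\item Look up $e^-$ and $e^+$ for $(u,\sigma,g)$.
\item If $e^-$ exists and is above $q$, set $t=e^-$ and repeat at $u$.
\item Otherwise, set $t=e^+$ if $e^+$ exists and is lower than $t$, and leave $u$.
\end{itemize}
After the leaf we return $t$, or ``none'' if $t$ is the sentinel. Each round
takes constant time.

\paragraph{Analysis}
Consider one round, and note that $y+\delta/K\leq g<y+2\delta/K$. Let
$e\in L(u)$ and $D=t-e$. If $e$ is below $q$, then $D(q_x)>\delta$. By
Observation \ref{obs:parallel}, $D(a)>\delta-\delta/K$, so
$e(a)<y+\delta/K\leq g$. Hence $e^+$, if it exists, is above $q$.

Call $e$ a {\em candidate\/} if it is above $q$ and lower than $t$, that is, if
$0<D(q_x)\leq\delta$. For a candidate, Observation \ref{obs:parallel} gives
$0<D(a)\leq D(q_x)+\delta/K$. Since $\delta-D(a)=e(a)-y$, it follows that
\begin{equation}\label{eq:cand}
y-\delta/K\leq e(a)<y+\delta\qquad\textnormal{and}\qquad
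e(q_x)-q_y\leq e(a)-y+\delta/K.
\end{equation}
In particular $|e(a)-g|\leq\delta<K^2\sigma$, so all candidates are within the
range of the table entry.

Suppose that $e^-$ exists and is above $q$. As $e^-(a)<g<t(a)$, it is a
candidate, and by (\ref{eq:cand}) the new value of $\delta$ is less than
$3\delta/K\leq\delta/\sqrt K$. Suppose instead that $e^-$ is missing or below
$q$. Then no candidate has $e(a)<g$, so if there are any candidates, the lowest
one is $e^+$. Thus we leave $u$ only when $L(u)$ has no segment that is above
$q$ and lower than $t$, and the final answer is correct.

The value $\delta$ never increases, and each repetition divides it by at least
$\sqrt K$. The whole query therefore has $O(\ell/\log K)$ repetitions, in
addition to one round for each of the $O(\ell/\log K)$ nodes. This proves Lemma
\ref{lem:short}.

\end{document}
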